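\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\tp}{top}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\K}{\mathcal K}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cU}{\mathcal U}
\newcommand{\eps}{\epsilon}

\begin{document}

\title{Skew products and a nuclear pair of exact non-nuclear $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By iterating labelings of finite graphs, we construct two minimal
principal twisted $r$-discrete groupoids which are not amenable but have
faithful regular representations. Their $C^*$-algebras $A_1$ and $A_2$
are simple, exact, monotracial and non-nuclear, and yet
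\[
A_1\otimes_{\max}A_2=A_1\otimes_{\min}A_2.
\]
The associated $\mathrm{II}_1$ factors are not injective, and every
bimodule between them is weakly contained in the coarse bimodule. The
main step is a norm estimate for skew-product graphs which is uniform
over all unitary representations of the labeling group.
\end{abstract}

\maketitle

\section{Introduction}

A labeling $c$ of the edges of a graph $E$ by a discrete group $G$
determines a covering graph, the skew product $E\times_cG$. Building on
work of Kumjian and Pask \cite{KP}, Kaliszewski, Quigg and Raeburn
\cite{KQR} showed that the crossed product of $C^*(E\times_cG)$ by the
translation action has a faithful regular representation. They proved
the same for skew products of amenable $r$-discrete groupoids, and they
used the word ``amenable'' for this faithfulness.

The relation between faithfulness and amenability has since become known
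as the weak containment problem. Faithfulness implies amenability for
actions of exact discrete groups on compact spaces \cite{Mat}, and for
$r$-discrete groupoids which are strongly amenable at infinity
\cite{Kra}. The implication fails for the non-exact groupoids of
\cite{Wil,AF}, and for an action of $PSL(2,\C)$ on the compact operators
\cite{BEW}.

There is a parallel question about tensor products. Call $(A,B)$ a
\emph{nuclear pair} if $A\otimes_{\max}B=A\otimes_{\min}B$. Neither
algebra need be nuclear: Kirchberg \cite{Kir} gave the example
$(B(\ell^2),C^*(\mathbb F_\infty))$, and Pisier \cite{Pi20} found a
non-nuclear $A$ for which $(A,A^{\mathrm{op}})$ is a nuclear pair. These
algebras are not exact. Zhao, Dong and Tao \cite{ZDT} recently proved
that $(A,C^*_r(\mathbb F_2))$ is a nuclear pair only when $A$ is
nuclear. One may therefore expect that two exact non-nuclear algebras
never form a nuclear pair, and that any two non-injective
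$\mathrm{II}_1$ factors are linked by a bimodule which is not weakly
contained in the coarse one.

We show that both expectations are wrong. We construct non-amenable
twisted principal groupoids $(Q_i,\Sigma_i)$, for $i=1,2$, such that the
algebras
\begin{equation}\label{intro1}
A_i=C^*(Q_i,\Sigma_i)=C_r^*(Q_i,\Sigma_i)
\end{equation}
are simple, exact and non-nuclear, and
\begin{equation}\label{intro2}
A_1\otimes_{\max}A_2=A_1\otimes_{\min}A_2
\end{equation}
(Theorem~\ref{main}). The $\mathrm{II}_1$ factors generated by $A_1$ and
$A_2$ are not injective, and all bimodules between them are weakly
coarse (Corollary~\ref{factors}). By \eqref{intro1}, weak containment
does not imply nuclearity even for an exact algebra with a
$C^*$-diagonal. Our method does not produce group algebras with property
\eqref{intro2}.

In Section~\ref{graphs} we use labeled graphs to map $C^*(\Lambda)$ into
matrices over $C^*(\Lambda')$, where $\Lambda$ and $\Lambda'$ are
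products of virtually free groups. We want these maps to carry the
reduced norm almost contractively to the \emph{full} norm. We treat the
edges in sparse blocks, one block at a time. Section~\ref{reduced} deals
with the regular representation and the characters of $\Lambda'$.
Section~\ref{full} shows that arbitrary representations do no better
than characters, provided that the blocks are labeled at very different
scales. In Section~\ref{groupoids} we iterate the construction. The
proof of one lemma is postponed to Section~\ref{memory}.

Several ideas are borrowed. The passage from linear to arbitrary
polynomials is Pisier's \cite{Pi96}. The estimate for characters is in
the tradition of \cite{BC,MOP}. The treatment of blocks combines
Lindeberg's replacement method with the Birman--Schwinger principle.
Lemma~\ref{definetti} is a de~Finetti theorem in the spirit of Brand\~ao
and Harrow \cite{BH}. Its proof uses von Neumann's model of measurement
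and a held-out sample, as in \cite{DF}.

\subsection*{Conventions.}
A \emph{standard group} is a finite direct product of groups $W_D$ with
$D\ge3$, where $W_D$ is the free product of $D$ copies of
$\mathbb Z/2$. Its \emph{generators} are the canonical involutions. We
write $\lambda$ for regular representations, $\tp H$ for the maximum of
the spectrum of $H$, and $P_\Theta$ for the projection onto
$\ell^2(\Theta)$. We refer to \cite{BO} for exactness.

Standard groups are exact, and we use this in the following form. Given
$R$ and $\delta>0$, there is a finite set $F\subset\Lambda$ such that
\begin{equation}\label{loc}
\tp Z\le\tp\bigl(P_FZ|_{\K\otimes\ell^2(F)}\bigr)+\delta\|Z\|
\end{equation}
for every Hilbert space $\K$ and every self-adjoint
$Z\in B(\K)\otimes\lambda(\C\Lambda)$ supported on words of length at
most $R$. Indeed, multiplying $Z$ entrywise by a property~A kernel
changes it very little, and gives an average of compressions of $Z$ to
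translates of one finite set.

\section{Labeled graphs and homomorphisms}\label{graphs}

Fix a standard group $\Lambda=\prod_{a\in I}W_a$. Let $S_a$ be the
generating set of $W_a$, and put $\Delta=\sum_a|S_a|$ and
$\beta=2\Delta+3$.

For each $a$, let $X_a$ be a graph on $n$ vertices which is a union of
perfect matchings indexed by $S_a$. An edge $e=\{x,x'\}$ then has a
color $s(e)\in S_a$. Write $P_e=P_{\{x,x'\}}$ and
$\sigma_e=E_{xx'}+E_{x'x}$, where the $E_{xx'}$ are matrix units. Let
$\Lambda'$ be another standard group, whose direct factors we call
\emph{registers}. Give each edge a sign $\omega(e)$ and a label $c(e)$,
which is a generator of $\Lambda'$, using disjoint sets of registers for
different $a$. The formula
\[
\psi(s)=\sum_{s(e)=s}\omega(e)\,\sigma_e\otimes c(e)
\]
defines a unital homomorphism
$\psi\colon C^*(\Lambda)\to B(\ell^2(\prod_aX_a))\otimes C^*(\Lambda')$.
Write $\psi_\pi$ for its composition with a representation $\pi$ of
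$\Lambda'$. The operators $\psi_\lambda(s)$ are signed adjacency
operators on the skew products $X_a\times_c\Lambda'$.

A \emph{pencil} over $I'\subseteq I$ is an expression
$h=b_0+\sum_sb_s\otimes s$, where $s$ runs over the $\Delta'$ generators
of $\prod_{a\in I'}W_a$ and the coefficients are self-adjoint operators
on a Hilbert space $\K$. It is \emph{normalized} if $\|b_s\|\le1$ and
$\Delta'\le b_0\le\beta-1-\Delta'$. Every pencil can be normalized by
scaling and adding a scalar. If we substitute self-adjoint contractions
for the generators of some factors and absorb those terms into $b_0$, we
get a normalized pencil over the remaining factors.

Fix $0<\eps<1$. Choose $r$ so that
\[
\kappa:=4\beta^2\eps^{-1}(1-\eps/\beta)^r\le\eps/\Delta,
\]
and fix any $g_0>2r+2$. All constants below are independent of $n$.

\begin{lem}\label{graphlem}
There is $\gamma>0$ such that, for all large even $n$, the $X_a$ can be
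chosen with girth at least $g_0$ and with the following property. The
graph induced on any set of at most $\gamma n$ vertices carries a random
forest which contains each of its edges with probability
$1-\eps/\Delta$.
\end{lem}

\begin{proof}
Increase $g_0$ if necessary, and choose $\delta>0$, so that
$(1+\delta)g_0/(g_0-1)\le(1-\eps/\Delta)^{-1}$. Take independent uniform
random matchings. The numbers of short cycles are asymptotically
Poisson, so the girth is at least $g_0$ with probability bounded away
from zero \cite{Wor}. The expected number of $j$-element sets spanning
at least $(1+\delta)j$ edges is at most $(C(j/n)^\delta)^j$. For small
$\gamma$ the sum of these over $j\le\gamma n$ tends to zero. So we may
assume that each set of $j\le\gamma n$ vertices spans at most
$(1-\eps/\Delta)^{-1}(j-1)$ edges. Edmonds' description of the convex
hull of the forests \cite{Edm} now gives the result.
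\end{proof}

By greedy coloring, partition the edges into \emph{blocks}
$B_1,\dots,B_J$, with $J$ constant. Each block lies in one $X_a$, and
distinct edges of a block are at distance greater than $r$. Let $P_\ell$
project onto the endpoints of $B_\ell$, so that
$\kappa\sum_\ell P_\ell\le\eps$. Put
\begin{gather*}
\eta=\frac\eps J,\qquad \zeta=\frac{\kappa\eta}{16\beta^2},\qquad
c_0=\frac{\eps}{\beta\log\Delta},\\
c_1=\frac1{16|I|\log\Delta},\qquad c_2=\frac{\eps^2}{2\beta^2},\qquad
c_3=\min\Bigl(\frac{c_0}4,\frac{c_1c_2}2\Bigr).
\end{gather*}
Define exponents by $\varrho_{J+1}=c_0$ and
$\varrho_\ell=c_3\varrho_{\ell+1}/7$, and put
$Y_\ell=\lceil n^{\varrho_\ell}\rceil$. The block $B_\ell$ gets $Y_\ell$
registers of its own. Each is a copy of $W_D$, where the constant $D$
will be fixed in Proposition~\ref{regprop}.

\begin{lem}\label{labellem}
For large $n$ the labeling can be chosen so that, for every $\ell$:
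\begin{enumerate}
\item each generator belonging to $B_\ell$ labels at most
$2n/(DY_\ell)$ edges;
\item distinct edges of $B_\ell$ labeled in the same register are at
distance at least $\log Y_\ell/(2\log\Delta)$;
\item given two walks of length at most $t\le\log^2n$ in the same $X_a$,
fewer than $4(\log n+2t\log\Delta)/\log Y_\ell$ registers of
$B_\ell,\dots,B_J$ occur on two distinct edges of their union.
\end{enumerate}
\end{lem}

\begin{proof}
Label the edges one at a time. Choose the register uniformly among those
allowed by (2), which are at least half of those of the block, and then
choose a generator uniformly. Chernoff's bound gives (1) with high
probability. For given $t$, the probability that $j$ registers occur as
in (3) is at most $n^2\Delta^{2t}(8t^2/Y_\ell)^j$. This is at most $1/n$
once $j$ reaches the stated bound.
\end{proof}

We fix such a labeling, and choose the signs $\omega(e)$ independently
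and uniformly at random.

Let $h$ be a normalized pencil over a single factor $a$. An
\emph{operator of type $h$} is an operator
\[
H=b_0+U+\sum_e\sigma_e\otimes b_{s(e)}v_e
\qquad\text{on }\ell^2(X_a)\otimes\K
\]
of the following kind. The operator $U$ is diagonal in $X_a$, with
$0\le U\le\eps$. Each \emph{weight} $v_e$ is either zero or a
self-adjoint unitary which commutes with the coefficients of $h$ and the
entries of $U$. Note that $0\le H\le\beta$. In the next two lemmas,
$\theta$ is any number with $\theta\ge\tp\lambda(h)+2\eps$.

\begin{lem}\label{small}
Let $H$ be of type $h$, and let $\Pi=1_{[\theta+\eps,\infty)}(H)$. If
$|\Theta|\le\gamma n$, the compression of $H$ to $\Theta$ is at most
$\theta$. For every $\Theta\subseteq X_a$,
\begin{equation}\label{deloc}
\|\Pi P_\Theta\|\le(\Delta^2|\Theta|/\gamma n)^{c_0}.
\end{equation}
\end{lem}

\begin{proof}
Keep only the edges of a forest in $\Theta$. Conjugation by a diagonal
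unitary makes all non-zero weights equal to $1$. Apart from $U$, the
result is a direct sum of compressions of $\lambda(h)$ to subtrees of
the Cayley tree, so it is at most $\tp\lambda(h)+\eps$. Averaging over
the random forest recovers the compression of $H$ up to $\eps$.

Let $t\ge0$ be maximal with $|\Theta|\Delta^{t+1}\le\gamma n$; if there
is no such $t$, then \eqref{deloc} is trivial. Applying the first part
to the $t$-neighborhood of $\Theta$ gives
$\|H^tP_\Theta\|\le\theta^t$. Hence
$\|\Pi P_\Theta\|\le(1-\eps/\beta)^t\le\Delta^{-c_0t}$.
\end{proof}

The next lemma linearizes the effect of one block.

\begin{lem}\label{block}
Let $B\subset X_a$ be a block, and let $P$ project onto its endpoints.
Let $H_0$ be of type $h$ with weight zero on $B$, and let $H(v)$ be
obtained by putting unitary weights $v=(v_e)$ on $B$. Suppose
$\theta+4\eps\le\alpha\le\beta$. There are a function
$f\colon[0,\beta]\to[0,\eta^{-1/2}]$ vanishing on $[0,\theta+2\eps]$, a
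self-adjoint diagonal operator $T_0$, and self-adjoint operators
$T_e=P_eT_eP_e$ with the following properties. If
$H_0\le\alpha-\eta$, then
\[
K(v)=f(H_0)\Bigl(T_0+\sum_{e\in B}v_eT_e\Bigr)f(H_0)
\]
satisfies:
\begin{enumerate}
\item[(a)] if $H(v)+\kappa P\le\alpha$, then $K(v)\le1-\zeta$;
\item[(b)] if $K(v)\le1$, then $H(v)\le\alpha$.
\end{enumerate}
The entries of $T_0$ and $T_e$ are polynomials in the coefficients of
$h$ and the entries of $U$. Their degrees and coefficients, and the
Lipschitz constant of $f$, are bounded in terms of $\eps,\beta,r,\eta$.
\end{lem}

\begin{proof}
Write $(\alpha-t)^{-1}=p_r(t)+\rho(t)$, where
\[
p_r(t)=\sum_{j<r}t^j\alpha^{-j-1},\qquad
\rho(t)=(t/\alpha)^r(\alpha-t)^{-1}.
\]
Let $\chi$ increase linearly from $0$ at $\theta+2\eps$ to $1$ at
$\theta+3\eps$, and be constant elsewhere. Put
$f(t)=\chi(t)\rho(\min(t,\alpha-\eta))^{1/2}$. Then
$0\le\rho-f^2\le\kappa/4\beta^2$ on $[0,\alpha-\eta]$.

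On the range of $P$, put $V=H(v)-H_0$, $V'=V+\kappa/2$, and
$G_0=Pp_r(H_0)P\ge1/\beta$. By the girth and the separation of the edges
of $B$, the operator $G_0$ is diagonal, and the weights cancel in its
entries. Let $H_e$ be the compression of $H_0$ to the $r$-neighborhood
of $e\in B$. Then $P_eG_0\le P_e(\alpha-H_e)^{-1}P_e$, and
$\alpha-H_e-P_eV\ge4\eps$ by Lemma~\ref{small}. Taking Schur
complements, we get $G_0^{-1}-V'\ge\eps$. So we can define
\[
T^\circ=V'+V'(G_0^{-1}-V')^{-1}V'.
\]
The function $(1-t)^{-1}$ can be approximated by a polynomial $p'$ on a
fixed interval containing the spectrum of $G_0^{1/2}V'G_0^{1/2}$. Thus
$T=V'+V'p'(G_0V')G_0V'$ can be made to satisfy
$\|T-T^\circ\|\le\zeta\eta$. This operator is a direct sum over $e\in B$
of $2\times2$ matrices, and its dependence on $v_e$ is through
conjugation by $\operatorname{diag}(1,v_e)$. So
$T=T_0+\sum v_eT_e$ as required.

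Now suppose $H_0\le\alpha-\eta$. For $b>0$ put
$G_b=G_0+b^{-1}Pf(H_0)^2P$. We have
\[
\langle G_b^{-1}\xi,\xi\rangle=
\min\{\langle G_0^{-1}\xi_0,\xi_0\rangle+b\|\phi\|^2:
\xi=\xi_0+Pf(H_0)\phi\}.
\]
Completing the square in $\xi_0$ shows that
\begin{equation}\label{BS}
V'\le G_b^{-1}\quad\Longleftrightarrow\quad f(H_0)T^\circ f(H_0)\le b.
\end{equation}
Let $G=P(\alpha-H_0)^{-1}P$. For $1-2\zeta\le b\le1+\zeta$ we have
$\|G_b-G\|\le\kappa/2\beta^2$, and hence
$\|G_b^{-1}-G^{-1}\|\le\kappa/2$. By Schur complements, the hypothesis
of (a) says that $V+\kappa\le G^{-1}$, and the conclusion of (b) says
that $V\le G^{-1}$. So (a) follows from \eqref{BS} with $b=1-2\zeta$,
and (b) follows with $b=1+\zeta$.
\end{proof}

We call $f(H_0)(\sum_ev_eT_e)f(H_0)$ the \emph{mean field} of the block.
When $\alpha>\beta$ the conclusion of (b) holds automatically, and we
will ignore this case.

\section{Labeled graphs: the reduced norm}\label{reduced}

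Let $h$ be a normalized pencil over $a$, and let $H$ be of type $h$,
with unitary weights $v_e$ and $U=0$. Tensor $\K$ with $\ell^2(W_a)$. In
this section we ignore blocks outside $X_a$. A \emph{$j$-th hybrid} of
$H$ is obtained by replacing the weights on each $B_i$ with $i\le j$ by
$\pm\lambda(s(e))$, with one sign for each block, and adding
$\kappa\sum_{i\le j}P_i$. Put $\theta=\tp\lambda(h)+2\eps$ and
\begin{equation}\label{alpha}
\alpha_j=\theta+4\eps+(J-j)\eta .
\end{equation}
We apply Lemma~\ref{block} to the block $B_j$ of each $(j-1)$-st hybrid,
with $\alpha=\alpha_{j-1}$.

\begin{lem}\label{hybrid}
If all the resulting mean fields have norm at most $\zeta$, then
$\tp H\le\tp\lambda(h)+7\eps$.
\end{lem}

\begin{proof}
We show by downward induction that all $j$-th hybrids are at most
$\alpha_j$. For $j=J$ this follows from Fell's absorption principle.
Assume it for $j$, and let $H_0$ be a $(j-1)$-st hybrid with $B_j$
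deleted. Averaging over the two signs on $B_j$ gives
$H_0\le\alpha_{j-1}-\eta$. Part (a) of Lemma~\ref{block}, averaged in
the same way, gives $f(H_0)T_0f(H_0)\le1-\zeta$. So $K(v)\le1$, and part
(b) completes the induction.
\end{proof}

\begin{prop}\label{regprop}
If the constant $D$ is large enough, then for all signs $\omega$ and all
normalized pencils $h$ over $I$,
\[
\tp\psi_\lambda(h)\le\tp\lambda(h)+7|I|\eps.
\]
\end{prop}

\begin{proof}
The coefficient space is arbitrary, so we may treat one factor $a$ at a
time. For a generator $u$ of a register, let $Q_u$ project onto the
words of that register which begin with $u$. Then
$\lambda(u)=Q_u\lambda(u)+\lambda(u)Q_u$. Fix a block $B$, and put
\[
T'=\sum_{e\in B}\omega(e)T_e\otimes\lambda(c(e)),\qquad
Q=\sum_{e\in B}P_e\otimes Q_{c(e)},
\]
so that $T'=QT'+T'Q$.

The operator $H_0$ acts trivially on the registers of $B$. On a basis
vector for those registers, $Q$ acts as some $P_\Theta$. Here $\Theta$
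consists of the endpoints of the edges carrying one prescribed label
from each register, so $|\Theta|\le4n/D$. By \eqref{deloc}, the mean
field has norm at most $CD^{-c_0}$, with $C$ independent of $D$ and $h$.
Choose $D$ so that this is at most $\zeta$, and apply
Lemma~\ref{hybrid}.
\end{proof}

Let $h$ be a normalized pencil over $I'$ with matrix coefficients, and
let $a\in I'$. Substitute $\lambda$ in the factor $a$, and compress to
the finite set given by \eqref{loc} with $R=1$ and $\delta=\eps/\beta$.
This gives a normalized pencil $h^a$ over $I'\setminus\{a\}$ with matrix
coefficients, and $\tp\lambda(h^a)\le\tp\lambda(h)$. Whatever is
substituted in the other factors, the compression lowers the top of the
spectrum by at most $\eps$.

\begin{prop}\label{charprop}
Let $h$ be a normalized pencil over $I'$ with matrix coefficients. With
probability tending to $1$ as $n\to\infty$, every character $\chi$ of
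$\Lambda'$ satisfies
\[
\tp\psi_\chi(h)\le\tp\lambda(h)+8|I'|\eps.
\]
\end{prop}

\begin{proof}
Fix $a\in I'$ and $\chi$, and absorb the other factors into the
coefficients. Each mean field in Lemma~\ref{hybrid} has the form
$\sum_{e\in B}\omega(e)Z_e$, where the operators
$Z_e=\chi(c(e))f(H_0)T_ef(H_0)$ do not depend on the signs on $B$. By
\eqref{deloc},
\[
\Bigl\|\sum_eZ_e^2\Bigr\|\le C\max_e\|P_ef(H_0)\|^2\le Cn^{-2c_0}.
\]
Approximate $f$ by a polynomial of bounded degree and use \eqref{loc}.
This shows that the norm of the mean field exceeds that of its
compression to a fixed finite subset of $W_a$ by at most $\zeta/2$. The
compression is a Rademacher series of matrices of size polynomial in
$n$. By the matrix Hoeffding inequality \cite{Tro}, its norm exceeds
$\zeta/2$ with probability at most $n^C\exp(-n^{2c_0}/C)$.

There are only $\exp(O(n^{c_0}))$ characters, and boundedly many
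hybrids. So with high probability Lemma~\ref{hybrid} applies for all
$\chi$, and gives $\tp\psi_\chi(h)\le\tp\psi_\chi(h^a)+8\eps$. Now use
induction on $|I'|$.
\end{proof}

\section{Labeled graphs: the full norm}\label{full}

We now replace arbitrary representations by characters, one block at a
time. We first describe a single step.

Let $h$ be a normalized pencil over $I'$ with coefficients in $M_k$. We
ignore blocks outside $I'$. For $a\in I'$ and a representation $\pi$ of
$\Lambda'$, let $h_{a,\pi}$ be the pencil over $a$ obtained by
substituting $\psi_\pi$ in the other factors. Suppose that
\begin{equation}\label{bulk}
\theta\ge\tp\lambda(h_{a,\pi})+2\eps
\qquad\text{for all $a\in I'$ and all $\pi$}.
\end{equation}
Fix $\ell$, and let $\pi$ be a representation on $\cH$ in which the
registers of $B_1,\dots,B_{\ell-1}$ act by scalars. Call the registers
of $B_{\ell+1},\dots,B_J$ \emph{fine}. Let $H_0$ be the operator
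$\psi_\pi(h)+\kappa\sum_{i<\ell}P_i$ with $B_\ell$ deleted. It acts on
$\mathfrak h\otimes\cH$, where
$\mathfrak h=\C^k\otimes\ell^2(\prod_{a\in I'}X_a)$. Deleting $B_\ell$
amounts to averaging over a change of sign in its generators. So
\eqref{deloc} holds for $H_0$ in every factor $a\in I'$, and it
continues to hold if we change the representation of the fine registers.

Let $\cU$ be the set of generators belonging to $B_\ell$, and $\cU_y$
the set of those in the register $y$. Take $f$, $T_0$ and $T_e$ from
Lemma~\ref{block}, with $\alpha=\alpha_{\ell-1}$ as in \eqref{alpha},
and put $T_u=\sum_{c(e)=u}\omega(e)T_e$. The $T_u$ have disjoint
supports, and the $\pi(u)$ commute with $H_0$, $T_0$ and all the
$T_{u'}$. For $w=(w_u)_{u\in\cU}$, write
$K[w]=f(H_0)(T_0+\sum_uw_uT_u)f(H_0)$.

\begin{lem}\label{definetti}
For large $n$, uniformly in $\pi$, the following holds. If
$K[x]\le1-\zeta$ for all $x\in\{\pm1\}^{\cU}$, then
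$K[(\pi(u))_u]\le1$.
\end{lem}

\begin{proof}
Write $Y=Y_\ell$ and $Y_+=Y_{\ell+1}$. Choose a small constant $\mu>0$,
then a much smaller constant $\zeta_1$, and then a polynomial $p$ within
$\zeta_1$ of $f$ on $[0,\beta]$. Let $g_j$ be the Bernstein polynomial
of degree $j$ on $[0,\beta]$ of the indicator function of
$[\theta+\frac32\eps,\infty)$. Then $0\le g_j\le1$. By Hoeffding's
inequality, $g_j$ is within $e^{-c_2j}$ of $0$ on $[0,\theta+\eps]$, and
of $1$ on $[\theta+2\eps,\beta]$. Put
\[
j_+=\lfloor c_1\log Y_+\rfloor,\qquad g=g_{j_+}(H_0),\qquad
F=g^mp(H_0),
\]
where the constant $m$ will be specified in Section~\ref{memory}. Then
$\|F-f(H_0)\|\le3\zeta_1+o(1)$. Let $A_0=FT_0F$ and $A_u=FT_uF$. For
small $\zeta_1$, the hypothesis and convexity give
\begin{equation}\label{classical}
A_0+\sum_ux_uA_u\le1-\tfrac78\zeta
\qquad\text{for }x\in[-1,1]^{\cU},
\end{equation}
and it is enough to show that $A_0+\sum_u\pi(u)A_u\le1-\zeta/8$.

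We take a random sample of the registers of $B_\ell$. Independently for
each $y$, let $\mathsf u_y=0$ with probability $1-\mu$, and otherwise
let $\mathsf u_y$ be uniform in $\cU_y$. Define
\[
\hat K=A_0+\frac D\mu\sum_{\mathsf u_y\ne0}
\pi(\mathsf u_y)A_{\mathsf u_y},
\qquad
\check K=A_0+\sum_{\mathsf u_y=0}\,\sum_{u\in\cU_y}\pi(u)A_u,
\]
and $N=(\hat K-A_0)-(1-\mu)^{-1}(\check K-A_0)$. Then
$\E\hat K=A_0+\sum_u\pi(u)A_u$, and $\|\hat K-N-\check K\|\le\zeta/4$ if
$\mu$ is small.

On $L^2(\mathbb R^{\cU})$, let $\mathsf p_u$ be the coordinate operators
and $\mathsf q_u=i\,\partial/\partial\mathsf p_u$. Let $\varphi$ be the
tensor power of a fixed smooth unit vector supported in $[-1,1]$. For a
unit vector $\xi\in\mathfrak h\otimes\cH$, put
\[
\mathsf K=\hat K+Y^{-1}\sum_u\mathsf p_uA_u,\qquad
\xi_t=e^{-it\mathsf K}(\xi\otimes\varphi),\qquad
\langle Z\rangle_t=\langle Z\xi_t,\xi_t\rangle .
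\]
Each $\xi_t$ is a smooth function of $\mathsf p$ supported in
$[-1,1]^{\cU}$. Since $\langle\mathsf K\rangle_t$ is constant, we have
$\langle\hat K\rangle_t=\langle\hat K\xi,\xi\rangle+O(1/Y)$. In
Section~\ref{memory} we prove that
\begin{equation}\label{promise}
\E\,|\langle N\rangle_t|\le\zeta/4\qquad\text{for }0\le t\le Y^3 .
\end{equation}

Consider the positive operator
\[
\Phi=\sum_{\mathsf u_y=0}\,\sum_{u\in\cU_y}
\Bigl(\sqrt{1+\mathsf q_u^2}-\pi(u)\mathsf q_u\Bigr).
\]
The operators $\pi(u)$ which occur here commute with $\mathsf K$. By
\eqref{classical},
\begin{align*}
Y\frac d{dt}\langle\Phi\rangle_t
&=\sum_{\mathsf u_y=0}\,\sum_{u\in\cU_y}
\Bigl\langle\Bigl(\frac{\mathsf q_u}{\sqrt{1+\mathsf q_u^2}}-\pi(u)\Bigr)
A_u\Bigr\rangle_t\\
&\le1-\tfrac78\zeta-\langle\check K\rangle_t .
\end{align*}
Since $\langle\Phi\rangle_0=O(Y)$, the average of
$\langle\check K\rangle_t$ over $[0,Y^3]$ is at most
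$1-\frac78\zeta+o(1)$. Taking expectations and using \eqref{promise}, we
get $\langle(\E\hat K)\xi,\xi\rangle\le1-\frac38\zeta+o(1)$.
\end{proof}

\begin{prop}\label{fullprop}
Let $h$ be a normalized pencil over $I'$ with matrix coefficients. With
probability tending to $1$ as $n\to\infty$, every unitary representation
$\pi$ of $\Lambda'$ satisfies
\[
\tp\psi_\pi(h)\le\tp\lambda(h)+8(|I|+|I'|)\eps .
\]
\end{prop}

\begin{proof}
We use induction on $|I'|$, the empty case being trivial. Applying the
inductive hypothesis to the pencils $h^a$, we may assume that
\eqref{bulk} holds with
\[
\theta=\tp\lambda(h)+(8|I|+8|I'|-5)\eps.
\]
We claim that $\psi_\pi(h)+\kappa\sum_{i\le\ell}P_i\le\alpha_\ell$
whenever the registers of $B_1,\dots,B_\ell$ act by scalars. For
$\ell=J$ this follows from Proposition~\ref{charprop}.

Assume the claim for $\ell$, and let $\pi$ be scalar on
$B_1,\dots,B_{\ell-1}$. Replacing the $\pi(u)$ for $u\in\cU$ by any
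signs $x_u$ gives a representation to which the claim applies. Hence
$H_0\le\alpha_{\ell-1}-\eta$, and Lemma~\ref{block}(a) gives
$K[x]\le1-\zeta$. Lemma~\ref{definetti} and Lemma~\ref{block}(b) now
give the claim for $\ell-1$. The case $\ell=0$ is the proposition.
\end{proof}

\begin{thm}\label{step}
Let $\Lambda$ be a standard group, let $\mathcal F$ be a
finite-dimensional subspace of $M_k(\C\Lambda)$, and let $\delta>0$.
There are signed labeled graphs of arbitrarily large girth such that:
\begin{enumerate}
\item $\|\psi_\pi(z)\|\le(1+\delta)\|\lambda(z)\|$ for all
$z\in\mathcal F$ and all representations $\pi$ of $\Lambda'$;
\item the map $\lambda(z)\mapsto\psi_\lambda(z)$ has completely bounded
norm at most $1+\delta$ on $\mathcal F$.
\end{enumerate}
\end{thm}

\begin{proof}
Enumerate a dense set of normalized pencils with matrix coefficients.
Choose $\psi^i$, with $\eps=1/i$, so that Proposition~\ref{regprop}
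holds and the conclusion of Proposition~\ref{fullprop} holds for the
first $i$ pencils. We show that $\psi^i$ works for large $i$.

Let $\sigma$ be an ultraproduct of representations $\psi^i_{\pi_i}$.
Then $\tp\sigma(h)\le\tp\lambda(h)$ for all pencils with matrix
coefficients. So $\lambda(s)\mapsto\sigma(s)$ is a unital completely
positive map on the span of $1$ and the generators. Any Arveson
extension to $C^*_r(\Lambda)$ has the generators in its multiplicative
domain. Hence $\|\sigma(z)\|\le\|\lambda(z)\|$ for all $z$, and (1)
follows by compactness.

For (2), put $\delta'=7|I|/i$. Suppose that
$1+\sum b_s\otimes\lambda(s)\ge0$. The same holds with all signs
changed, so $\|b_s\|\le1$. Proposition~\ref{regprop} gives
$1+\delta'+\sum b_s\otimes\psi^i_\lambda(s)\ge0$. It follows that
$\lambda(s)\mapsto(1+\delta')^{-1}\psi^i_\lambda(s)$ extends to a unital
completely positive map $\phi$ on $C_r^*(\Lambda)$. Since $\phi$ sends
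the generators nearly to unitaries, Stinespring's theorem gives
$\|\phi(\lambda(w))-\psi^i_\lambda(w)\|=O(|w|\sqrt{\delta'})$ for
$w\in\Lambda$. As $\mathcal F$ involves only finitely many $w$, this
proves (2).
\end{proof}

\section{Twisted groupoids and tensor products}\label{groupoids}

\begin{thm}\label{main}
There are twisted groupoids $(Q_1,\Sigma_1)$ and $(Q_2,\Sigma_2)$, with
each $Q_i$ second countable, Hausdorff, $r$-discrete, minimal and
principal, such that the algebras $A_i=C^*(Q_i,\Sigma_i)$ have the
following properties.
\begin{enumerate}
\item The regular representation of $A_i$ is faithful, and $A_i$ is
unital, simple and exact, with a unique tracial state $\tau$.
\item The $\mathrm{II}_1$ factor $M_i=\pi_\tau(A_i)''$ is not injective.
In particular, $A_i$ is not nuclear and $Q_i$ is not amenable.
\item $A_1\otimes_{\max}A_2=A_1\otimes_{\min}A_2$.
\end{enumerate}
\end{thm}

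\begin{proof}
Let $D_0=10^4$, $\Lambda_0=W_{D_0}\times W_{D_0}$, $N_0=1$, and
$\delta_j=2^{-j-2}$. Given $\Lambda_j$ and $N_j$, put
$\cA_j=M_{N_j}(\C\Lambda_j)$. Let $\tau_j$ be its canonical trace, let
$\|\cdot\|_r$ be its reduced norm, and let $\mathcal F_j$ consist of the
elements supported on words of length at most $j+1$.

Apply \eqref{loc} to $z^*z$. We get $R_j>\max(j,R_{j-1})$ such that any
trace $\tau$ which agrees with $\tau_j$ on words of length at most $R_j$
satisfies
\begin{equation}\label{lower}
\|\pi_\tau(z)\|\ge(1-\delta_j)\|z\|_r
\qquad\text{for all $k$ and all }z\in M_k(\mathcal F_j).
\end{equation}
Now apply Theorem~\ref{step} to $\mathcal F_j$ and $\delta_j$, with
girth greater than $R_j$. This gives $\Lambda_{j+1}$, $N_{j+1}$ and a
homomorphism $\operatorname{id}\otimes\psi\colon\cA_j\to\cA_{j+1}$. It
does not increase word length. It preserves the trace on words of length
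at most $R_j$, because such words, if non-trivial, fix no point of
$\prod_aX_a$.

Let $A=\varinjlim M_{N_j}(C^*(\Lambda_j))$. The factors of $\Lambda_j$
are treated on separate graphs with separate registers. So
$A=A_1\otimes_{\max}A_2$, where $A_i$ is the limit arising from the
$i$-th factor of $\Lambda_0$. The $\tau_j$ converge to a tracial state
$\tau$ on $A$ which satisfies \eqref{lower} for every $j$.

For $z\in\mathcal F_j$, Theorem~\ref{step}(1) and \eqref{lower} give
\[
\|z\|_A\le(1+\delta_j)\|z\|_r
\le(1+\delta_j)(1-\delta_j)^{-1}\|\pi_\tau(z)\|.
\]
Every element of the algebraic limit comes from $\mathcal F_j$ for all
large $j$. Hence $\pi_\tau$ is faithful. Norms in the representation of
a trace are lower semicontinuous under convergence of traces, so
Theorem~\ref{step}(2) gives
\begin{equation}\label{upper}
\|z\|_{M_k(A)}\le\prod_{j'\ge j}(1+\delta_{j'})\,\|z\|_r
\qquad\text{for all $k$ and all }z\in M_k(\mathcal F_j).
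\end{equation}
By \eqref{lower} and \eqref{upper}, the image of $\mathcal F_j$ in $A$
is completely isomorphic to a subspace of the exact algebra
$M_{N_j}(C_r^*(\Lambda_j))$, with constants tending to $1$. Thus $A$ is
exact \cite[Chapter~17]{PiOS}.

Let $\mathcal D\subset A$ be the limit of the algebras of scalar
diagonal matrices. The \emph{monomials} $E_{xx'}\otimes w$, with
$w\in\Lambda_j$, normalize $\mathcal D$ and span a dense subalgebra. Let
$z$ be such a monomial, and let $e$ be a diagonal matrix unit at a later
stage $j'$. Then $eze$ is either zero or $\pm e\otimes w'$ with
$|w'|\le|w|$. If $w'\ne1$ and $R_{j'}\ge|w|$, then all such compressions
of $eze$ vanish at the next stage. So $eze\in\C e$ at all late stages.

It follows that pure states of $\mathcal D$ extend uniquely to $A$, and
that $\sum_eeze$ converges in norm to a conditional expectation onto
$\mathcal D$. This expectation preserves every trace. Hence it is
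faithful, and $\tau$ is the only tracial state. It also maps each ideal
into itself. So a non-zero ideal contains a diagonal matrix unit, and
therefore equals $A$. Thus $A$ is simple, which proves (3). The $A_i$
are exact, being subalgebras of $A$, and the same argument shows that
each is simple and monotracial with a $C^*$-diagonal.

By the theorems of Kumjian and Renault \cite{Kum,Ren}, we have
$A_i\cong C_r^*(Q_i,\Sigma_i)$ for a twisted groupoid of the kind
stated. The monomials correspond to sections supported on compact open
bisections, and these bisections cover $Q_i$. The algebraic limit
therefore maps into $C_c(Q_i,\Sigma_i)$. By the universal property of
the algebras $M_{N_j}(C^*(\Lambda_j))$, this map extends to a
homomorphism $A_i\to C^*(Q_i,\Sigma_i)$. The homomorphism is surjective
by a partition of unity, and it is a section of the regular
representation. This proves (1).

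Finally, let $w_s\in A_i$ be the images of the $D_0$ generators of the
$i$-th factor of $\Lambda_0$. By \eqref{upper} and Fell absorption,
\begin{equation}\label{gap}
\Bigl\|\sum_sw_s\otimes\bar w_s\Bigr\|_{\min}
\le2\Bigl\|\sum_s\lambda(s)\Bigr\|<4\sqrt{D_0}<D_0 .
\end{equation}
In an injective finite factor this norm would equal $D_0$. This proves
(2).
\end{proof}

\begin{cor}\label{factors}
Every $M_1$--$M_2$ bimodule is weakly contained in the coarse bimodule.
A von Neumann algebra which embeds unitally in both $M_1$ and $M_2$ is
injective, and neither factor contains $L(\mathbb F_2)$.
\end{cor}

\begin{proof}
A binormal representation of $M_1\odot M_2$ is $\min$-continuous on
$A_1\odot A_2$. Since $A_1$ is exact, it is $\min$-continuous on
$M_1\odot M_2$ \cite[Lemma~9.2.9 and Theorem~9.3.1]{BO}. The
anti-automorphisms $E_{xx'}\otimes w\mapsto E_{x'x}\otimes w^{-1}$ are
compatible with the connecting maps, so $M_2\cong M_2^{\mathrm{op}}$.
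This gives the first assertion. If $P$ embeds in both factors, then
$L^2M_1\otimes_PL^2M_2$ contains the standard $P$-bimodule. So the
standard bimodule is weakly coarse, and $P$ is injective.

For the last assertion we use \cite[Lemma~2.4]{ZDT}. It says that if
$y_1,\dots,y_d$ lie in a von Neumann algebra and
$\|\sum y_s\otimes\bar y_s\|\le1$, then $\lambda_s\mapsto y_s/2$ extends
to a normal unital completely positive map on $L(\mathbb F_d)$, where
the $\lambda_s$ are the free generators. By \eqref{gap}, we may take
$d=D_0$ and let $y_s$ be right multiplication by $w_s/20$ on $L^2M_2$.
If $M_1$ contains $L(\mathbb F_2)$, then it contains $L(\mathbb F_d)$.
Composing with the conditional expectation and evaluating at the trace
vector gives a binormal state on $M_1\odot M_2$. Its value on
$\sum\lambda_s\otimes w_s$ is $250$, whereas the minimal norm of this
element is $2\sqrt{D_0-1}<200$. This is a contradiction, and the same
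argument applies to $M_2$.
\end{proof}

\section{The evolution does not overfit the sample}\label{memory}

It remains to prove \eqref{promise}. The operator $N$ is small on every
vector which is independent of the sample, but $\xi_t$ depends on the
sample. The dependence stored in $\mathfrak h$ costs only a power of
$n$. The difficulty lies with the fine registers, which may be
infinite-dimensional. We begin with a moment inequality that involves no
dimension.

\begin{lem}\label{khin}
Let $Z_y$ be independent self-adjoint random operators with mean zero,
each taking finitely many values. Suppose that $Z_y^2\le a_y$, where the
$a_y$ are deterministic and $\sum_ya_y\le\delta$. Then
$\E\|(\sum_yZ_y)^q\phi\|^2\le(4q\delta)^q$ for every deterministic unit
vector $\phi$.
\end{lem}

\begin{proof}
On the $L^2$-space of random vectors, let $\E_y$ average over the $y$-th
variable. Multiplication by $Z=\sum Z_y$ raises the eigenvalue of
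$\sum_y(1-\E_y)$ by at most one. Since $\E_yZ_y\E_y=0$, we have
$Z_y=(1-\E_y)Z_y+\E_yZ_y(1-\E_y)$. The Cauchy--Schwarz inequality now
gives $|\langle Z\phi_1,\phi_2\rangle|\le2\sqrt{q\delta}$ for unit
vectors $\phi_1,\phi_2$ in the span of the eigenspaces with eigenvalue
at most $q$. Apply this $q$ times.
\end{proof}

\begin{proof}[Proof of \eqref{promise}]
We keep the notation of Lemma~\ref{definetti}. Write $N=FT_*F$, where
$T_*$ is a linear combination of the $\pi(u)T_u$ with bounded random
coefficients. Put
\[
F'=g_{\lceil\log Y\rceil}(H_0)\,p(H_0),\qquad
N'=F'T_*F',\qquad N''=p(H_0)T_*p(H_0).
\]
All three versions of $N$ are polynomials in the generators of the fine
registers. If $\zeta_1$ is small, then $N$ and $N'$ are within
$\zeta/16$ of $N''$, in every representation of those registers.

\smallskip\noindent
\emph{Step 1: a test for the size of $N$.}
Let $\Gamma$ be the product of the fine registers. Let $A$ be a random
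set containing each fine register independently with probability $\nu$,
a small constant, and let $\Gamma_A$ be the product of the registers in
$A$. On $\cH\otimes\ell^2(\Gamma_A)$, let the registers in $A$ act by
$\lambda$ and the others by $\pi$. Let $N'_A$ and $N''_A$ be the
resulting versions of $N'$ and $N''$.

The operator $N''_A-N''\otimes1$ is bounded, and it vanishes at
positions which are farther than a fixed distance from all edges with
register in $A$. Each position lies within that distance with
probability $O(\nu)$. So for small $\nu$ we have
$\E\|(N''_A-N''\otimes1)(\xi_t\otimes\delta_1)\|\le\zeta/16$. It is
therefore enough to show that, for some constant $q$,
\begin{equation}\label{goal}
\E\|(N'_A)^q(\xi_t\otimes\delta_1)\|^2=o(1).
\end{equation}

Let $P_y$ project onto the endpoints of the edges labeled in the
register $y$ of $B_\ell$. By \eqref{deloc} and the choice of $g_j$, we
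have $\|P_yF'\|\le Y^{-c_3}$ in every representation of $\Gamma$. Thus
$N'_A$ is a sum over $y$ as in Lemma~\ref{khin}, with
$a_y=CY^{-2c_3}F'P_yF'$. So we can fix $q$ such that
\begin{equation}\label{start}
\E\|(N'_A)^q(\phi\otimes\delta_1)\|^2\le n^{-2|I|-5}
\end{equation}
for every unit vector $\phi$ independent of the sample and of $A$.

Introduce a second copy $\mathfrak h_2$ of $\mathfrak h$, and a
maximally entangled unit vector
$\Omega\in\mathfrak h_2\otimes\bar{\mathfrak h}_2$. Let $Z$ be $(N')^q$
acting on $\mathfrak h_2\otimes\cH$, and let $Z_A$ be the corresponding
version of $(N'_A)^q$. Expanding in a basis of $\mathfrak h$ shows that
\begin{equation}\label{tele}
\|(N'_A)^q(\xi_t\otimes\delta_1)\|
\le\dim\mathfrak h\cdot\|Z_A(\xi_t\otimes\Omega\otimes\delta_1)\|.
\end{equation}
The registers of $B_\ell$ enter $Z$ only through operators which commute
with $\mathsf K$. So $Z$ fails to commute with $\mathsf K$ only because
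of the fine registers.

\smallskip\noindent
\emph{Step 2: an intertwining relation.}
Fix the sample, and regard $\mathsf p\in[-1,1]^{\cU}$ as a parameter.
Write $Z=\sum_{z\in\Gamma}Z_z\pi(z)$, where the $Z_z$ do not involve the
fine registers. Each $z$ which occurs is the product of the fine labels
along a system of walks, one in each $X_a$, of length at most
$L=O(\log n)$. The number $L$ does not depend on $m$. A \emph{mark} is
an element obtained from such a $z$ by replacing some coordinates by
$1$. By Lemma~\ref{labellem}(2), the coordinates of marks have bounded
length.

For a mark $w\in\Gamma_A$, let $Z^{A,w}$ be the sum of
$Z_z\pi(z_{A^c})$ over those $z$ whose $A$-component is $w$. Define an
operator into a direct sum indexed by the pairs $(A,w)$ by
\[
\mathbf Z\phi=\bigl(\mathbb P(A)^{1/2}Z^{A,w}\phi\bigr)_{A,w}.
\]
Then $\|\mathbf Z\phi\|^2=\E_A\|Z_A(\phi\otimes\delta_1)\|^2$.

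Let $u$ be a generator of a fine register $y$. If $y\in A$, then
$Z^{A,w}$ commutes with $\pi(u)$. If $y\notin A$, then
$Z^{A,w}=\sum_{w'}\pi(w')Z^{A\cup\{y\},ww'}$, where $w'$ runs over the
register $y$. Hence
\begin{equation}\label{intertwine}
\mathbf Z\pi(u)=(\pi(u)+S_u)\mathbf Z,
\end{equation}
where $(S_u\phi)_{A,w}=0$ for $y\in A$, and otherwise
\[
(S_u\phi)_{A,w}=\sqrt{\frac{1-\nu}\nu}\,\sum_{w'}
[\pi(w'),\pi(u)]\,\phi_{A\cup\{y\},ww'} .
\]
Only boundedly many $w'$ occur, so $\|S_u\|\le C$. The operator $S_u$
erases the $y$-coordinate of the mark, and it vanishes when that
coordinate is $1$ or $u$.

We use a tilde to indicate that each fine $\pi(u)$ has been replaced by
$\pi(u)+S_u$. By \eqref{intertwine},
$\mathbf Ze^{-it\mathsf K}=e^{-it\tilde{\mathsf K}}\mathbf Z$. We will
show that
\begin{equation}\label{growth}
\|e^{-it\tilde{\mathsf K}}\|\le n\qquad\text{for }0\le t\le Y^3.
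\end{equation}
Since $\dim\mathfrak h\le kn^{|I|}$, this combines with \eqref{start}
and \eqref{tele} to give \eqref{goal}.

\smallskip\noindent
\emph{Step 3: nilpotence.}
Write $\tilde H_0=H_0+R$, so that $\|R\|\le C$. We claim that, for a
suitable constant $m$, any product of at most $mj_+$ factors $H_0$ and
$R$ vanishes if at least $m$ of the factors are $R$.

Expand such a product along walks. In a non-zero term, each factor $R$
erases a different coordinate $y$ of a mark. It does so at an edge whose
label $u$ lies in the register $y$, and the erased coordinate is neither
$1$ nor $u$. So the walk which produced the mark contains a different
edge labeled in the register $y$. Lemma~\ref{labellem}(3), with
$t=L+mj_+$, shows that the number of such registers is less than
\[
\frac{4|I|(\log n+2L\log\Delta)}{\log Y_+}+\frac m2 .
\]
The first term is bounded, so the claim holds for large $m$.

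Put $d=\tilde g-g$. The claim gives $d^m=0$. It also gives
$\|d\|\le n^{o(1)}$, as follows. Rescale $[0,\beta]$ to $[-1,1]$, and
expand $g_{j_+}$ in the Chebyshev polynomials $U_j$ of the second kind;
the coefficients are bounded by $1$. The generating function
$(1-2tx+t^2)^{-1}$ gives
\[
U_j(H_0+R)=\sum_i2^i\sum_{j_0+\dots+j_i=j-i}
U_{j_0}(H_0)RU_{j_1}(H_0)\cdots RU_{j_i}(H_0).
\]
Only the terms with $i<m$ survive, and $\|U_j(H_0)\|\le j+1$.

\smallskip\noindent
\emph{Step 4: the growth bound.}
Write $\mathsf K=g^m\mathsf Tg^m$, where $\mathsf T$ is a polynomial of
bounded degree, and put $d'=\tilde{\mathsf T}-\mathsf T$. Let
$\Pi=1_{[\theta+\eps,\infty)}(H_0)$. Call an operator \emph{negligible}
if its norm is at most $n^{o(1)}Y_+^{-c_3}$. Then $(1-\Pi)g$ is
negligible.

On the summand $(A,w)$, let $\mathcal E$ project onto the positions
having some coordinate within distance $2j_+$ of an edge labeled in a
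register where $w\ne1$. There are $O(\log n)$ such registers. By
Lemma~\ref{labellem}(1) and the choice of $c_1$, the vertices concerned
have density at most $Y_+^{-1/2}$ in each $X_a$. So \eqref{deloc} shows
that $\mathcal E\Pi$ is negligible, and hence so is $\mathcal Eg$. Each
of $d$, $d'$ and $d\mathsf T$ is unchanged by right multiplication by
$\mathcal E$. Therefore
\[
d\Pi,\qquad dg,\qquad d'g,\qquad d\mathsf Tg
\]
are all negligible.

Now expand
$\tilde{\mathsf K}=(g+d)^m(\mathsf T+d')(g+d)^m$. Since $d^m=0$, each
surviving term has a $g$ among its first $m$ factors. Looking at the
leftmost $g$ shows that $(1-\Pi)\tilde{\mathsf K}$ is negligible.
Looking at the rightmost $d$ or $d'$ shows that
$(\tilde{\mathsf K}-\mathsf K)\Pi$ is negligible. So $\tilde{\mathsf K}$
differs by a negligible operator from
\[
\mathsf K_1=\Pi\mathsf K\Pi+\Pi\tilde{\mathsf K}(1-\Pi).
\]
This operator is triangular with self-adjoint diagonal part, so
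$\|e^{-it\mathsf K_1}\|\le M:=1+Y^3\|\tilde{\mathsf K}\|\le Y^3n^{o(1)}$
for $0\le t\le Y^3$. The Dyson series gives
\[
\|e^{-it\tilde{\mathsf K}}\|
\le M\exp\bigl(MY^3\|\tilde{\mathsf K}-\mathsf K_1\|\bigr)
\le M\exp\bigl(n^{o(1)}Y^6Y_+^{-c_3}\bigr).
\]
By the choice of the exponents, $Y_+^{c_3}\sim Y^7$. This proves
\eqref{growth}, and with it \eqref{promise}.
\end{proof}

\end{document}
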